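# Small-data blowup and the sharp lifespan for the stably stratified 2D Boussinesq equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that arbitrarily small Schwartz perturbations of the stably stratified rest state of the inviscid Boussinesq equations on ℝ² can blow up in finite time. The shortest lifespan among smooth localized data of size ε is comparable to ε⁻² log²(1/ε).

## 1. Introduction

Perturbations $U=(u,\rho)$ of a fluid at rest with density $-x_2$ satisfy
$$\partial_tu+u\cdot\nabla u+\nabla p=-\rho e_2,\qquad \partial_t\rho+u\cdot\nabla\rho=u_2,\qquad \operatorname{div}u=0\quad\text{on }\mathbb R^2.\tag{1}$$
Let $T^*(U_0)$ be the maximal existence time in $H^3$. If it is finite, then $\int_0^{T^*}\|\nabla U\|_\infty dt=\infty$. Put $\|U\|_{(N)}=\sum_{|\alpha|\le N}\|\langle x\rangle^N\partial^\alpha U\|_2$.

**Theorem 1.** *Let $N\ge10$. There are $c,C_N>0$ such that the following hold for all sufficiently small $\varepsilon$.*

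*(i) Every datum with $\|U_0\|_{(N)}\le\varepsilon$ satisfies $T^*(U_0)\ge c\,\varepsilon^{-2}\log^2(1/\varepsilon)$.*

*(ii) Some Schwartz datum with $\|U_0\|_{(N)}\le\varepsilon$ satisfies $T^*(U_0)\le C_N\,\varepsilon^{-2}\log^2(1/\varepsilon)$.*

**Previous results.** Elgindi and Widmayer [EW] proved $T^*\gtrsim\varepsilon^{-4/3}$; see [JK] for nonlocalized data. The best known bound for localized data is $T^*\gtrsim\varepsilon^{-2}$, due to Jurja and Widmayer [JW]. They asked whether solutions then stay regular or become singular. For large $N$ our norm dominates theirs, so (ii) answers this question and shows that their exponent is optimal. By contrast, small localized solutions are global for the β-plane [PW] and Euler–Coriolis [GPW, RT] equations.

Blowup from smooth data with *large* derivatives is recent. The cascade method of Córdoba and Martínez-Zoroa led to forced Boussinesq blowup [CLM, AB] and unforced Euler blowup [O, ABC]. Unforced Boussinesq blowup was proved on $\mathbb T^2$ by Chen, Hou and Xiang [CHX], and on $\mathbb R^2$ by Shao, Wei and Zhang (see [SWZ, Theorem 1.4]). These results do not cover smooth small perturbations of a stable state. For (1), nonexistence is known at $H^2$ regularity [BM], and instabilities of internal waves are proved in [BMP, BFM].

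**The mechanism.** A small dispersing solution leaves a shear of size $\varepsilon t^{-1/2}$ at the origin, oscillating at frequency 1. By parametric resonance it amplifies a short wave of frequency $1/2$ by $\exp(c\varepsilon\sqrt t)$. This sets the time scale. The amplified wave in turn amplifies three more waves, which we tune to start a Rayleigh–Taylor cascade.

**Credit.** The boundary value problem in time, the one-sided pressure Hessian bound and the asymmetric profiles come from [O]. Carrying a residual from stage to stage appears in [ABC]. Stopping a wave when its vorticity returns to zero appears in [AB, CHX]. Condition (M1) below is modelled on Grenier's [G]. We prove all the versions we need. The new ingredients are the analysis beyond time $\varepsilon^{-2}$ and the passage from small dispersive waves to the cascade.

We write $x^\perp=(-x_2,x_1)$ and $\hat b=b/|b|$. The Leray projection $\mathbb P$ acts as the identity on densities.

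## 2. The lower bound

Write (1) as $\partial_tU=LU+Q(U,U)$, where
$$L(u,\rho)=(-\mathbb P(\rho e_2),u_2),\qquad Q(V,V')=-\mathbb P(v\cdot\nabla V'),$$
and $v$ is the velocity of $V$. The operator $L$ is skew-adjoint and commutes with $S=x\cdot\nabla$. Moreover $L^2=-\omega(D)^2$, where $\omega=|\xi_1|/|\xi|$. For the Littlewood–Paley projections $\Delta_j$,
$$\|\Delta_je^{tL}V\|_\infty\lesssim2^{2j}\langle t\rangle^{-1/2}\|\Delta_jV\|_1,\qquad \|\Delta_je^{tL}V\|_{L^4_tL^\infty}\lesssim2^j\|\Delta_jV\|_2.\tag{2}$$
The first estimate is from [EW], and the second follows by $TT^*$.

On $[0,T]$, $T\ge2$, define $\|V\|_{\mathcal X}=\|V(0)\|_{H^3}+\|(\partial_t-L)V\|_{L^1H^3}$ and
$$\mathsf d(V)=\sum_{i=0}^1\sum_{2^j\ge1/(8T)}(2^j+2^{-j})\|\Delta_jS^iV\|_\infty,\qquad \mathsf e(V)=\sum_{i=0}^1\|S^iV\|_{H^3}.$$
By (2),
$$\|V\|_{L^4W^{1,\infty}}\lesssim\|V\|_{\mathcal X},\qquad\|\mathsf d(V)\|_{L^4_t}\lesssim\log T\,(\|V\|_{\mathcal X}+\|SV\|_{\mathcal X}).\tag{3}$$

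**Lemma 2.** $\|Q(V,V')\|_2\lesssim(\log T)^{1/2}\mathsf d(V)\mathsf d(V')+T^{-1}\mathsf e(V)\mathsf e(V')$.

*Proof.* By Bernstein's inequality, removing the frequencies below $1/T$ from both factors costs the second term. Write the remaining velocity as $\nabla^\perp\psi$. Then $\|S\psi\|_\infty\lesssim\mathsf d(V)$ and $\|S\psi\|_2\lesssim T\mathsf e(V)$. Polar coordinates give
$$|\nabla^\perp\psi\cdot\nabla V'|\le|x|^{-1}\big(|S\psi||\nabla V'|+|\nabla\psi||SV'|\big).$$
Use this with sup norms on $1\le|x|\le T^2$, and with $L^2\times L^\infty$ on $|x|\ge T^2$. On $|x|\le1$, estimate the product directly. ∎

*Proof of Theorem 1(i).* Let $T=c\varepsilon^{-2}\log^2(1/\varepsilon)$, $V=e^{tL}U_0$ and $W=U-V$. By (2) and Lemma 2,
$$\|V\|_{W^{5,\infty}}\lesssim\varepsilon\langle t\rangle^{-1/2},\qquad\|Q(V,V)\|_{L^1H^4}\lesssim\varepsilon^2\log^2T.$$
Both $\frac d{dt}\|W\|_{H^4}$ and $\|(\partial_t-L)W\|_{H^3}$ are at most a constant times
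$$(\|V\|_{W^{5,\infty}}+\|W\|_{W^{1,\infty}})\|W\|_{H^4}+\|Q(V,V)\|_{H^4}.$$
As long as $\int\|W\|_{W^{1,\infty}}\le1$, Gronwall's inequality gives $\|W\|_{H^4}\lesssim\varepsilon^2(\log T)^2e^{C\varepsilon\sqrt T}\lesssim\varepsilon^{1.9}$ for small $c$. Hence $\|W\|_{\mathcal X}\lesssim\varepsilon^{1.8}$. By (3), $\int\|W\|_{W^{1,\infty}}\lesssim T^{3/4}\varepsilon^{1.8}\ll1$. The bootstrap closes. ∎

## 3. Inserting a wave

All constants in this section are absolute unless they carry a subscript $j$.

### 3.1. Gevrey norms

Put
$$\|f\|_{r,q}=\sum_\alpha\frac{r^{|\alpha|}}{\alpha!\,|\alpha|!}\|\partial^\alpha f\|_{L^q}.$$
For operators we use the same definition, with operator norms and $\partial_j\mathcal T=[\partial_j,\mathcal T]$. Norms in time may be moved inside the sum at the cost of halving $r$. We use three facts.

* **(G1)** These norms are submultiplicative, and $\|\partial f\|_{r'}\le Cr^{-1}(1-r'/r)^{-2}\|f\|_r$ for $r'<r$.
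* **(G2)** If $\|\mathcal T\|_{1/P}\le P$, $\|\mathcal T^{-1}\|\le P$ and $P\ge2$, then $\|\mathcal T^{-1}\|_{P^{-4}}\le2P$. This follows from Leibniz's rule for $\mathcal T\mathcal T^{-1}=I$.
* **(G3)** We have $\|f\circ Y\|_r\le\|f\|_{r'}$ if $r'$ bounds the part with $\alpha\ne0$ of each $\|Y_i\|_{r,\infty}$. For $q=2$ we require that $Y$ preserve area. This follows from Faà di Bruno's formula and $j!\,k_1!\cdots k_j!\le(k_1+\dots+k_j)!$.

By Picard iteration and (G3), a vector field with $\int\|z\|_{r,\infty}dt\le r/2$ has a flow map satisfying $\|Y-\mathrm{id}\|_{r/2,\infty}\le\int\|z\|_{r,\infty}dt$. Maps close to the identity are inverted in the same way.

Fix a radial Gevrey cutoff $0\le\chi\le1$, supported in the unit disc and equal to 1 for $|a|\le1/2$.

### 3.2. Flows and waves

A *flow* on $[0,T]$, $T\ge1$, is a solution $U$ of (1) with a force $\mathcal F$ added to the right side of the momentum equation. Both $U$ and $\mathcal F$ are required to be odd in $x$ and to lie in $C_tH^\infty$.

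Let $X(t,a)$ be the particle map, $F=\nabla_aX$, and $\varrho=\rho-x_2$. Then $X(t,0)=0$, $\det F=1$ and $\varrho\circ X=\varrho_0$. The flow has *size* $P$ and *error* $\mathfrak e$ if, for all $t$,
$$T\le P,\quad\|\partial_t^jF\|_{1/P,\infty}\le P\ \ (j\le2),\quad\|\nabla\varrho_0\|_{1/P,\infty}\le P,\quad\|\mathcal F\circ X\|_{1/P,2}\le\mathfrak e.$$
Define
$$H=-(\ddot F+e_2\otimes\nabla\varrho_0)F^{-1}.$$
When $\mathcal F=0$, this is the Hessian of the total pressure. Inequalities for $H$ refer to its quadratic form.

Write a perturbation of $(u,\rho)$, composed with $X$, as $(Fz,\vartheta)$, where $\operatorname{div}z=0$. The linearized equations with source $G$ are
$$\mathbb PF^T(F\dot z+2\dot Fz+\vartheta e_2-G_1)=0,\qquad\dot\vartheta+z\cdot\nabla\varrho_0=G_2.\tag{4}$$

For a vector $m\ne0$, put $b(t)=F(t,0)m$ and $\gamma=m\cdot\nabla\varrho_0(0)$. A *wave with direction $m$* is a solution $y$ of
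$$(|b|^2\dot y)^{\cdot}=\gamma b_2y.\tag{5}$$
Its propagator means that of the first-order system for $(|b|^2\dot y,\gamma y)$. We identify $(m,y)$ with $(\hat m,|m|^2y)$, and set
$$\mathfrak h=\gamma b_1y-2(b^\perp\cdot\dot b)\dot y.$$
Since $\ddot b=-Hb-\gamma e_2$, the function $w=|b|y$ satisfies
$$\ddot w=\mathcal Vw,\qquad\mathcal V=|\partial_t\hat b|^2-\hat b\cdot H(t,0)\hat b.\tag{6}$$
The Riccati equation for $\dot w/w$ gives the following.

**(R)** Suppose $\mathcal V\ge-K^2$, and initially $w>0$ and $\dot w\ge-Kw$. Then $w>0$ and $\dot w\ge-2Kw$ for a further time $1/(5K)$. Also, $\dot w/w$ never exceeds the larger of its initial value and $\sup|\mathcal V|^{1/2}$.

**Proposition 3.** *There is $C_0$ with the following property. Let $P\ge C_0$ and $k\ge P^{C_0}$. Take a flow of size $P$ and error $\mathfrak e$, a wave $(m,y)$ with $|m|=1$, and an odd $2\pi$-periodic profile $f$ with $f'(0)=1$ and $\|f\|_{1/P,\infty}\le P$. Let $g:[0,T]\to(0,1]$ satisfy $|\dot g|\le Pg$ and $g(0)\le1/k$. Assume*

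* **(O)** *$|y|+|\dot y|\le Pg$, and the propagator of (5) from $t'$ to $t\ge t'$ has norm at most $Pg(t)/g(t')$.*

*Assume also one of the following.*

* **(M1)** *The $L^2$ propagator of (4) has norm at most $Pg(t)^2/g(t')^2$, and $\mathfrak e\le k^{-2}\min g^2$.*
* **(M2)** *For each $G$, (4) has a solution with initial value supported in $|a|\le P$ and $\|(z,\vartheta)\|_{L^\infty L^2}\le P\|G\|_{L^2L^2}$. Moreover $\mathfrak e\le k^{-2}$.*

*Then there is a flow $U'$ of size $k^{C_0}$ and error $\exp(-k^{1/30})$ such that*
$$\begin{aligned}F'&=F(I+y\Phi\,m\otimes m^\perp)+O(1/P)\quad\text{in }C_t^2L^\infty,\\ \nabla\varrho_0'&=\nabla\varrho_0+O(1/P),\qquad H'=H+\Phi\,\mathfrak h\,\hat b^\perp\otimes\hat b^\perp+O(1/P).\end{aligned}\tag{7}$$
*Here $\Phi(a)=\chi(a/\ell)f'(km^\perp\cdot a)$ for some $\ell\ge k^{-1/2}$. For every $j$,*
$$\|U'(0)-U(0)\|_{(j)}\le C_jP^{C_0(j+1)}\big(k^jg(0)+k^{-1}\big).\tag{8}$$
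*Under (M1) the term $k^{-1}$ is absent. The new flow depends continuously on a scalar factor multiplying $y$.*

*Proof.* Let $\bar g=g^2$ under (M1) and $\bar g=1$ under (M2). The numbers $r\ll\ell$ below are fixed negative powers of $P$.

*Step 1: the mean solver.* The operator $\mathbb PF^TF\mathbb P$ is positive on divergence-free fields, with inverse bounded by $P^C$. By (G2), (4) is therefore an ODE $\dot W=\mathcal AW+\tilde G$ in $L^2$, with $\|\mathcal A\|_r\le P^C$.

Use the Hilbert norms of $(W,\dot W)/\bar g$ and $\tilde G/\bar g$ in $L^2L^2$. Under (M1), let $\mathcal T=\partial_t-\mathcal A$, restricted to $W(0)=0$. Under (M2), put $\chi_P=\chi(\cdot/2P)$ and
$$\mathcal T(W,\psi,\beta)=\big(\dot W-\mathcal AW,\ W(0)-(\nabla^\perp(\chi_P\psi),\chi_P\beta)\big),\qquad(\psi,\beta)\in H^1\times L^2.$$
In both cases $\mathcal T$ is onto and $\|(\mathcal T\mathcal T^*)^{-1}\|\le P^C$. By (G1) and (G2), the right inverse $\mathcal T^*(\mathcal T\mathcal T^*)^{-1}$ has Gevrey norm at most $P^C$. It preserves oddness. Using the ODE once more, we obtain a linear solver with
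$$\sup_t\bar g^{-1}\|(W,\dot W)\|_{r,2}\le P^C\sup_t\bar g^{-1}\|G\|_{r,2}.$$
The same holds for every smaller radius.

*Step 2: the oscillatory solver.* Define $b$ and $\gamma$ at every label $a$, and consider
$$(|b|^2\alpha)^{\cdot}+b_2\beta=G_1,\qquad\dot\beta+\gamma\alpha=G_2\tag{9}$$
for functions of $(t,a,\theta)$, $\theta\in\mathbb T$, supported in $|a|\le\ell$. On such functions, freezing the coefficients at $a=0$ changes the system by an operator of Gevrey norm at most $P^C(\ell+r)$. By (O) and a Neumann series, the solution with zero data obeys the bound of Step 1 with weight $g$.

Let $(\alpha^0,\beta^0)$ solve the homogeneous system with data $\chi(a/\ell)f(\theta)(\dot y,-\gamma y)(0)$. Its weighted Gevrey norm is at most $P^C$, and
$$\alpha^0=\chi(a/\ell)f(\theta)\big(\dot y+O(P^C\ell)\big).\tag{10}$$
The remainder is independent of $\theta$, and the bound holds in $C^1_t$.

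*Step 3: iteration.* The perturbed fields solve (1) without force if $\mathbb P\mathcal M=0$ and $\dot\vartheta+z\cdot\nabla(\varrho_0+\vartheta)=0$, where
$$\mathcal M=F^T\big(F\dot z+2\dot Fz+\vartheta e_2+z\cdot\nabla(Fz)+\mathcal F\circ X\big).$$
Put $h=1/k$ and replace $\nabla$ by $D=\nabla_a+km^\perp\partial_\theta$. Take
$$z=-h^2D^\perp\partial_\theta^{-1}\alpha+h^{3/2}\bar z=h\alpha m-h^2\nabla_a^\perp\partial_\theta^{-1}\alpha+h^{3/2}\bar z,\qquad\vartheta=h\beta+h^{3/2}\bar\vartheta.$$
Here $\alpha,\beta$ have zero $\theta$-mean and are supported in $|a|\le\ell$. The fields $\bar z,\bar\vartheta$ do not depend on $\theta$, and $\operatorname{div}\bar z=0$.

We require the $\theta$-mean of $\mathcal M$ to be a gradient. We require its oscillatory part $\tilde{\mathcal M}$ to be curl-free, that is,
$$m\cdot\tilde{\mathcal M}=h\,\partial_\theta^{-1}\operatorname{curl}_a\tilde{\mathcal M}.$$
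Since $m\cdot m^\perp=0$, the oscillatory part of $z$ contributes $O(h)$ to the operator $z\cdot D$. The mean part contributes $O(h^{1/2})$, and only $O(h^{3/2})$ on functions independent of $\theta$.

Divide the oscillatory equations by $h$ and the mean equations by $h^{3/2}$. For $\mathbf W=(\alpha,\beta,\bar z,\bar\vartheta)$ we obtain (9) and (4) with sources $h^{1/2}\mathcal N(\mathbf W)$, where $\mathcal N$ is a polynomial of degree two.

Every term of the oscillatory source is local in $a$ and contains a factor involving $\alpha$, $\dot\alpha$ or $\beta$. It therefore has the right support and the weight $g$. The mean source consists of products of two oscillatory factors, products of two mean factors, and $h^{-2}\mathcal F\circ X$. It has the weight $\bar g$, because $g^2\le\bar g\le1$. Counting Sobolev embedding, $\mathcal N$ loses at most five derivatives in $(a,\theta)$.

Starting from $(\alpha^0,\beta^0,0,0)$, perform $J=\lfloor k^{1/25}\rfloor$ Picard iterations with the two solvers. Decrease the radius by $r/(2J)$ each time. By (G1), each step contracts differences by $P^Ch^{1/2}J^{10}\le1/2$. The total correction is $O(P^Ch^{1/2})$ at radius $r/4$, and the final residual is $O(P^C2^{-J})$.

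Now set $\theta=km^\perp\cdot a$. The field $\tilde{\mathcal M}$ is supported in the unit disc, so its curl controls its Leray projection in $L^2$. Both residuals are thus at most $k^C2^{-J}$ at radius $k^{-C}$.

*Step 4: the new particle map.* We have $X'=X\circ Y$, where $Y$ is the flow map of $z$. It lifts to the flow map $(\mathsf Y,\Theta)$ of $(z,km^\perp\cdot z)$ on $\mathbb R^2\times\mathbb T$. This vector field has Gevrey norm $O(P^Ch^{1/2})$. By (G3),
$$\mathsf Y=a+hm\int_0^t\alpha^0dt'+O(P^Ch^{3/2})$$
in Gevrey norm, with two time derivatives. This gives the size bound. Together with (10) and $|y(0)|\le Ph$, it gives the formulas for $F'$ and $\nabla\varrho_0'$ in (7), with errors as small as any fixed power of $1/P$.

For the third formula, direct computation shows that replacing $F$ by $F(I+y\,m\otimes m^\perp)$ changes $H$ by
$$-(\ddot yb+2\dot y\dot b-\gamma ye_2)\otimes b^\perp.$$
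By (5), this equals $\mathfrak h\,\hat b^\perp\otimes\hat b^\perp$.

Finally, subtract from the new density the integral of its residual along trajectories. The density is then exactly transported, and the change is absorbed in the force. By (G3), the error is at most $k^C2^{-J}\le\exp(-k^{1/30})$. At $t=0$ only $(\alpha^0,\beta^0)$ and the mean part contribute. The mean part is supported in $|a|\le2P$ and vanishes under (M1), which gives (8). The construction has finitely many steps, so it is continuous in the amplitude. ∎

**Lemma 4.** *Enlarge $C_0$ if necessary. Suppose a flow has size $P\ge e^T+C_0$ and error $P^{-C_0}$, and that $\|\langle x\rangle^{1/2}U(0)\|_2\le1$. Suppose that for some $t_0<T$,*
$$\int_0^{t_0}\|\nabla U\|_\infty dt\le\log P,\qquad H\le(T-t_0)^{-2}\ \text{ on }[t_0,T]\times\mathbb R^2.$$
*Then the solvability statement in (M2) holds with $P^{C_0}$ in place of $P$.*

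*Proof.* On $[t_0,T]$ put $z=\dot\zeta$, $\vartheta=-\zeta\cdot\nabla\varrho_0+\int_{t_0}^tG_2$ and $\xi=F\zeta$. Then (4) becomes
$$\mathbb PF^T\Big(\ddot\xi+H\xi-G_1+e_2\int_{t_0}^tG_2\Big)=0.$$
Take $\zeta\in H^1_0([t_0,T];L^2)$ divergence-free. By Poincaré's inequality,
$$\iint\big(|\dot\xi|^2-\xi\cdot H\xi\big)\ge\tfrac12\iint|\dot\xi|^2.$$
The Lax–Milgram lemma gives a solution. Continue it backward to $t=0$ using the Eulerian energy estimate. The resulting solution $W$ of (4) satisfies $\|W\|_{L^\infty L^2}\le P^C\|G\|$. It remains to localize $W(0)$.

Let $\mathcal U(t)$ be the unitary propagator of $\partial_tV+\mathbb P(u\cdot\nabla V)=LV$, where $V=(v,\vartheta)$. Its pressure is $q_1+q_2$, with $\|q_1\|_2\lesssim\|u\|_\infty\|v\|_2$ and $|q_2|\lesssim|x|^{-1}*|\vartheta|$. The Stein–Weiss inequality [SW] gives $\||x|^{-1/2}q_2\|_2\lesssim\||x|^{1/2}\vartheta\|_2$. Hence
$$\Big|\frac d{dt}\int\langle x\rangle|V|^2\Big|\lesssim\int\langle x\rangle|V|^2+\|u\|_\infty\|V\|_2^2.$$
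So $\mathcal U(t)^{\pm1}$ has norm at most $P^C$ with the weight $\langle x\rangle^{1/2}$. By duality the same holds with the weight $\langle x\rangle^{-1/2}$.

The flow $U$ itself solves this equation, up to its force. Interpolating with $\|\nabla^2U\|_\infty\le P^C$ gives
$$|\nabla U|\le P^C(R^{-1/4}+P^{-C_0})^{1/3}\quad\text{for }|x|\ge\sqrt R.$$

Cut off the density and the stream function of $W(0)$ with $\chi(\cdot/2R)$, normalizing the stream function to have mean zero on $|x|\le2R$. The discarded part $V_0$ vanishes on $|x|\le R$, and $\|V_0\|_2\lesssim\|W(0)\|_2$. Thus $V=\mathcal U(t)V_0$ has $L^2$ norm at most $P^CR^{-1/4}\|G\|$ on $|x|\le\sqrt R$.

Subtracting $V$ from $W$ changes the source by $v\cdot\nabla U$. When $R$ is a large fixed power of $P$ and $C_0$ is large, this change has norm at most $\frac12\|G\|$. A Neumann series finishes the proof. ∎

## 4. The dispersing wave

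From now on $T=C_*\varepsilon^{-2}\log^2(1/\varepsilon)+O(1)$, with $C_*$ to be chosen, and $A_0(t)=\varepsilon\langle t\rangle^{-1/2}$. All constants are fixed before $\varepsilon\to0$. The symbol $\lessapprox$ allows powers of $\log(1/\varepsilon)$. To prove (ii) it suffices to carry out the construction along a subsequence of any given sequence $\varepsilon\to0$.

**Lemma 5.** *There is a fixed Schwartz field $u_0$ with the following property. For every fixed $M$ there is a flow $U^0$ on $[0,T]$ with datum $\varepsilon(u_0,0)$, size $\varepsilon^{-3}$ and error $\varepsilon^M$, such that:*

*(a) $F=I+O(\varepsilon^{1/3})$ in $C^2_tL^\infty$.*

*(b) $F(t,0)=I+A_0\sin(t-\pi/4)\,e_2\otimes e_1+E(t)$, with $\int_0^T|E|=o(1)$.*

*(c) The propagator of (4) has norm at most $C\exp(0.6\int_{t'}^tA_0)$.*

*Proof.* Fix a small $\eta$. Let $u_0=\nabla^\perp\psi_0$, where $\partial_1^2\psi_0$ has Fourier transform $\varphi_1(|\xi|)\varphi_2(\xi_2/|\xi|)$. The bump functions $\varphi_1,\varphi_2\ge0$ are supported within $\eta$ of 1 and 0 respectively. We take $\varphi_2$ even and maximal at 0. The linear solution is
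$$V_1=(\dot\zeta,\zeta_2),\qquad\zeta=\omega^{-1}\sin(t\omega)u_0.$$

The phase of $e^{it\omega}$ is $(\pm te_1+|\xi|x)\cdot\hat\xi$. It is nonstationary for $|x|\ge4\eta t$. Otherwise its critical angle is nondegenerate, with second derivative of size $t(1+O(\eta))$. Normalize $\varphi_1$ suitably. For smooth even symbols $\mathfrak s$ of degree zero, stationary phase in the angle gives
$$\begin{aligned}(\mathfrak s(D)e^{it\omega}\partial_1^2\psi_0)(0)&=\mathfrak s(e_1)e^{i(t-\pi/4)}t^{-1/2}+O(t^{-3/2}),\\ \|\mathfrak s(D)e^{it\omega}\partial_1^2\psi_0\|_\infty&\le(1+C\eta)\sup|\mathfrak s|\,t^{-1/2}+O(t^{-3/2}).\end{aligned}\tag{11}$$
The supremum is taken over the Fourier support.

For $j\ge2$ solve $(\partial_t-L)V_j=\sum_{i+l=j}Q(V_i,V_l)$ with zero data. Each $V_j$ has compact Fourier support, and $S$ obeys a Leibniz rule on $Q$, up to a multiple of $Q$. Lemma 2, (3) and induction give, for all $n$,
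$$\|\mathsf d(S^nV_j)\|_{L^2_t}\lessapprox T^{(j-1)/4}\ \ (j\ge1),\qquad\|S^nV_j\|_{\mathcal X}\lessapprox T^{(j-2)/4}\ \ (j\ge2).$$
Consequently
$$\|\varepsilon^jV_j\|_{\mathcal X}\lessapprox\varepsilon^{j/2+1}\ (j\ge2),\quad\|\varepsilon^jV_j\|_{L^2L^\infty}\lessapprox\varepsilon^{(j+1)/2},\quad\|\varepsilon^jV_j\|_{L^1L^\infty}\lessapprox\varepsilon^{(j-1)/2}.\tag{12}$$
A long enough finite sum $\sum\varepsilon^jV_j$ has residual smaller than any prescribed power of $\varepsilon$. Make its density exactly transported, as in Step 4 above. This defines $U^0$.

(a) The map $(\mathrm{id}-\varepsilon\zeta)\circ X$ is the flow map of
$$(u-\varepsilon\dot\zeta-\varepsilon u\cdot\nabla\zeta)\circ(\mathrm{id}-\varepsilon\zeta)^{-1}.$$
By (12), the time integral of the Gevrey norm of this field is $\lessapprox\varepsilon^{1/2}$. Now (G3) gives (a) and the size bound.

(c) For an Eulerian linearized solution $W=(v,\vartheta)$,
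$$\tfrac12\tfrac d{dt}\|W\|_2^2=-\int(v\cdot\nabla U)\cdot W.$$
The main part of the integrand is
$$|v_1(v_2\partial_1u_2+\vartheta\partial_1\rho)|\le\tfrac12|\partial_1(u_2+i\rho)||W|^2.$$
The other entries of $\nabla V_1$ carry symbols of size $O(\eta)$. By (11) and (12), the growth rate is at most $(\frac12+C\eta)A_0$ plus a function with integral $o(1)$.

(b) Evaluate everything at the origin. Since $\nabla\varrho_0=-e_2$ and $\det F=1$,
$$F_{11}=1-\partial_2\rho,\qquad F_{21}=\partial_1\rho,\qquad(F_{12}/F_{11})^{\cdot}=\partial_2u_1/F_{11}^2.$$
By (11) and (12), the first column of $F$ has the claimed form.

The reflection symmetry $x_1\mapsto-x_1$ of (1) sends $V_j$ to $(-1)^jV_j$. So only even $j$ contribute to $\partial_2\rho$ at the origin, and only odd $j$ contribute to $\partial_2u_1$. By (12), $\int|\partial_2\rho\,\partial_2u_1|\lessapprox\varepsilon^{5/2}$.

It remains to estimate $\int_0^t\partial_2u_1$. The term $j=1$ is $O(\varepsilon\langle t\rangle^{-3/2})$ by (11). The terms $j\ge7$ are $\lessapprox\varepsilon^3$. For $j=3,5$, the Fourier support of $V_j$ lies near odd multiples of $e_1$, where $L$ is invertible. Hence
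$$\Big\|\int_0^t\varepsilon^jV_j\Big\|_{H^3}\lesssim\|\varepsilon^jV_j\|_{\mathcal X}\lessapprox\varepsilon^{5/2}.$$
Thus $\int_0^T|F_{12}|\lessapprox\varepsilon^{1/2}$. The determinant gives $F_{22}$. ∎

## 5. Parametric amplification

Let $m,\tilde m$ be unit vectors. Suppose that, with $A$ and $E$ small,
$$b=m+A(t)\cos(2\varpi t+\psi)(\tilde m^\perp\cdot m)\tilde m+O(E),\qquad\gamma=-m_2+O(E).$$
For $Z=|b|^2\dot y+i\gamma y$, equation (5) becomes
$$\dot Z=-im_2Z+iA\cos(2\varpi t+\psi)\big(c(m)Z+2\mu(m)\bar Z\big)+O(A^2+E)|Z|.\tag{13}$$
Here $c(m)$ is real and bounded, and
$$\mu(m)=\tfrac14(\tilde m^\perp\cdot m)(\tilde m_2+2m_2\,m\cdot\tilde m).$$
Factor out $e^{i\varpi t}$ and a constant phase. Remove the terms of zero time average by a real-linear change of variables $I+O(A)$. The new unknown satisfies
$$\dot{\mathcal Z}=|\mu|A\bar{\mathcal Z}-i(m_2+\varpi)\mathcal Z+O\big(A^2+|\dot A|+E+A|m_2+\varpi|\big)|\mathcal Z|.\tag{14}$$

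### 5.1. The first wave

For $U^0$ we have $\tilde m=e_2$, $\varpi=1/2$ and $A=A_0$. Take $m^{(1)}=(\sqrt3/2,-1/2)$. Then
$$|\mu|=\mu_0:=3\sqrt3/16>0.3.$$
By Lemma 5(b), the remainder coefficient in (14) has integral $o(1)$. So the propagator is $O(\exp(\mu_0\int A_0))$. The solution with $\mathcal Z(0)=1$ equals $(1+o(1))\exp(\mu_0\int_0^tA_0)$.

Fix a small constant $\sigma$. Adjusting $T$ by $O(1)$, we obtain a wave
$$y_1=A_1(t)\big(\cos\tfrac{t-T}2+o(1)\big),\qquad A_1(t)=\sigma\exp\Big(-\mu_0\int_t^TA_0\Big),$$
with the corresponding formulas for two derivatives.

Choose a fixed profile with $|f'|\le1$ and $\|f'\|_{BMO}+\|f'\|_{L^1}\le\delta$. To obtain one, mollify $\min\{1,\delta'\log_+(1/|\theta|)\}$ with $\delta'\ll\delta$, subtract the mean and normalize.

Apply Proposition 3 with $g=A_1/\sigma$, $P=\varepsilon^{-3}$ and $k=\varepsilon^{-3C_0-90}$. Condition (M1) follows from Lemma 5(c), because $2\mu_0>0.6$ and $M$ is arbitrary. We have $g(0)=\varepsilon^{2\mu_0\sqrt{C_*}+o(1)}$. So for $C_*=C_*(N)$ large, the datum changes by at most $\varepsilon^2$ in $\|\cdot\|_{(N)}$.

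The new flow $U^1$ has error $\exp(-\varepsilon^{-3})$, and
$$F^1=I+y_1\Phi\,m^{(1)}\otimes m^{(1)\perp}+O(\varepsilon^{1/3}).$$
Also $\|\Phi\|_{BMO}\lesssim\delta$. Indeed, the cutoff is almost constant on discs of radius below $1/k$, and $|\Phi|$ has mean $O(\delta)$ on larger discs.

For $U^1$ we have $\tilde m=m^{(1)}$ and $\varpi=1/4$. Up to sign, the resonant directions are $(\sqrt{15}/4,\mp1/4)$. They give $|\mu|\approx0.066$ and $|\mu|\approx0.025$ respectively. Put $m^{(2)}=(\sqrt{15}/4,-1/4)$ and $\mu_1=|\mu(m^{(2)})|$.

The small BMO norm ensures that no perturbation, at any frequency, grows much faster than this resonant wave.

**Lemma 6.** *If $\delta$ and $\sigma$ are small, the propagator of (4) for $U^1$ has norm at most*
$$C\exp\int_{t'}^t\big(\tfrac32\mu_1A_1+C\varepsilon^{1/3}\big).$$

*Proof.* Use the unknowns $(\mathbb PF^TFz,\vartheta)$. The first equation of (4) becomes
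$$\partial_t\mathbb PF^TFz=\mathbb P\big((\dot F^TF-F^T\dot F)z-\vartheta F^Te_2\big).$$
The generator is $L+A_1\mathcal B_\Phi(t)+O(\sigma A_1+\varepsilon^{1/3})$ in operator norm. Each term of the time-periodic operator $\mathcal B_\Phi$ is a product of one factor $\Phi$ and smooth multipliers of degree zero. For $\Phi\equiv1$, its symbol at $\xi\perp m$ is the coefficient of $A$ in (13).

As $\tau_0\to\infty$, the nonresonant terms average to zero. So for a large absolute $\tau_0$, uniformly in $t$,
$$\Big\|\int_0^{\tau_0}e^{-sL}\mathcal B_1(t+s)e^{sL}ds\Big\|\le1.1\,\mu_1\tau_0.$$
By the Coifman–Rochberg–Weiss theorem [CRW], the commutator of $\Phi$ with a smooth multiplier of degree zero has $L^2$ operator norm $O(\|\Phi\|_{BMO})$. Commute $\Phi$ to the left and use $|\Phi|\le1$. By Duhamel's formula, the propagator over a time $\tau_0$ has norm at most
$$1+\tau_0A_1\big(1.1\mu_1+C(\delta+\sigma)\big)+C\varepsilon^{1/3}.$$
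Multiplying these bounds proves the lemma. ∎

### 5.2. Pumped waves

Put $\Gamma=\int_0^TA_1\asymp\varepsilon^{-2}\log(1/\varepsilon)$ and $E_0(t)=e^{-\sigma^2(T-t)}+\varepsilon^3$.

Consider a flow on $[0,T']$, where $0\le T-T'=O(1)$, together with a direction $m$. Call them *admissible* if the following hold.

* The size is at most $e^{C\sqrt\sigma\,\Gamma}$ with $C$ absolute, and the error is at most $\exp(-\varepsilon^{-3})$.
* $\nabla\varrho_0=-e_2+O(\varepsilon^3)$ and $\|F-F^1\|_\infty+\|\dot F-\dot F^1\|_\infty\le\varepsilon^{-1/10}E_0$.
* $|\hat m-m^{(2)}|\le\sigma^2$ and $(F-F^1)(t,0)\hat m=O(E_0)$.

Then (14) holds with $E\le\sigma^2$ up to a time $t_-=T-O(1)$, and $\int E=o(\Gamma)$. Define $t_\sigma$ by $A_1(t_\sigma)=\sigma^{3/2}$. The formula for $A_1$ gives $\int_0^{t_\sigma}A_1\le2\sqrt\sigma\,\Gamma$. On $[t_\sigma,t_-]$,
$$\dot{\mathcal Z}=A_1\big(\mu_1\bar{\mathcal Z}+O(\sqrt\sigma)|\mathcal Z|\big).$$
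So the cone $|\operatorname{Im}\mathcal Z|\le\operatorname{Re}\mathcal Z$ is invariant. Inside it, $\operatorname{Re}\mathcal Z$ grows at the rate $(\mu_1+O(\sqrt\sigma))A_1\ge\sigma^2$.

The *pumped wave* is the solution with $\mathcal Z(t_\sigma)=1$, or any multiple of it. It depends continuously on the coefficients and has three further properties.

**(P1)** For $t\le t_-$, we have $|Z(t)|=O(E_0(t))|Z(t_-)|$. This follows from the growth rate just computed.

**(P2)** Translate time by $-T$. Suppose that $b$ and $\gamma$ converge in $C^1_{\rm loc}$ on a half-line where the limit of $b$ does not vanish. Then the normalized pumped waves converge to the solution of the limit equation that decays at $-\infty$. Indeed, every limit decays by (P1). Constancy of the Wronskian makes the decaying solution unique up to a factor.

**(P3)** A pumped wave of size $\varepsilon^{-O(1)}$ at time $T'$ can be inserted with any profile of Gevrey size $\varepsilon^{-O(1)}$. The datum changes by at most $\varepsilon^2$ in $\|\cdot\|_{(N)}$.

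To prove (P3), take $g=\exp(-\mu_1\int_t^TA_1)$, $P=e^{C\sqrt\sigma\,\Gamma}$ and $k=P^{C_0}$. The term $-i(m_2+\varpi)\mathcal Z$ in (14) does not change $|\mathcal Z|$, and the interval $[t_-,T']$ costs a factor $e^{o(\Gamma)}$. This gives (O).

The generator in the proof of Lemma 6 differs from that for $U^1$ by an operator of norm at most $\varepsilon^{-1}E_0$. This also costs only $e^{o(\Gamma)}$. Since $\frac32\mu_1<2\mu_1$, condition (M1) holds. Finally $g(0)=e^{-\mu_1\Gamma}$, so (8) proves the claim when $\sigma=\sigma(N)$ is small. We use (P3) only three times, so $C$ remains absolute.

## 6. A wave that comes to rest while horizontal

A flow on $[0,T_*]$ with a wave $(m,y)$ is *$(\tau,K)$-primed* if $100\le K\le\tau^{-1/100}$ and, with $t_*=T_*-\tau$,
$$b(T_*)=e_1,\qquad y(t_*)=1,\qquad\dot y(t_*)=0,\qquad\gamma\ge1/K,\qquad\dot b_2(T_*)\ge1/K,$$
$$|m|^{\pm1},\ \ \|\nabla\varrho_0\|_\infty,\ \ \|F\|_{C^2_tL^\infty},\ \ \|y\|_{C^2}\ \le K.$$
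The wave has not yet been inserted. Taylor's formula gives
$$\mathfrak h>0\quad\text{on }[T_*-K^{-5},T_*].\tag{15}$$

We will use the following identity, which is checked by differentiation. Let $y$ solve (5), and let $\nu$ be a constant. Where $y\ne\nu$,
$$Y\text{ solves (5) with coefficients }\big((\nu-y)b,\ \nu\gamma\big)\iff(\nu-y)Y\text{ solves (5) with }(b,\gamma).\tag{16}$$

We first work in the limit $\varepsilon=0$, with time translated to $(-\infty,0]$. At the origin,
$$F^1=I+\sigma\cos(t/2)\,m^{(1)}\otimes m^{(1)\perp}.$$
Let $m=m^{(2)}$, $b=F^1m$ and $\gamma=1/4$, and let $y$ be the decaying wave. By uniqueness and the growth rate in the cone,
$$y(t+8\pi)=\varkappa\,y(t),\qquad\varkappa-1\asymp\sigma.$$
Normalize $y$ to have a local maximum $y(t_0)=1$ at some $t_0<-10\pi$. Then $y<1$ before $t_0$. Let $y^\sharp$ solve (5) with $y^\sharp(t_0)=0$ and $\dot y^\sharp(t_0)=1/4$. On $|t-t_0|\le10\pi$, in $C^2$,
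$$y=\cos\tfrac{t-t_0}4+O(\sigma),\qquad y^\sharp=\sin\tfrac{t-t_0}4+O(\sigma).$$
For $\nu\in[1,\sqrt\varkappa]$, let $t_\nu$ be the first time after $t_0$ at which $y=\nu$. Then $t_0+8\pi-t_\nu\asymp\sqrt\sigma$, so
$$\dot y(t_\nu)\asymp\sqrt\sigma,\qquad-y^\sharp(t_\nu)\asymp\sqrt\sigma.\tag{17}$$

For large $\Lambda$, put $F^2=F^1(I-\Lambda y\,m\otimes m^\perp)$. The direction $m_\nu=\nu m+m^\perp/\Lambda$ has coefficients
$$B=F^2m_\nu=(\nu-y)b+F^1m^\perp/\Lambda,\qquad\gamma_\nu=\nu\gamma+O(1/\Lambda).$$
Note that $b^\perp\cdot B=1/\Lambda$ and $b_2<0$. So $B_2$ has a simple zero $T_\nu$, which tends to $t_\nu$ as $\Lambda\to\infty$. At this zero, $\dot B_2>0$ and $B_1>0$.

Let $Y$ be the decaying wave with coefficients $(B,\gamma_\nu)$, chosen in the same cone as $y$. Put $\Omega=|B|^2\dot Y$.

**Lemma 7.** *Let $\sigma$ be small and then $\Lambda$ large. Then $\Omega(T_\nu)$ has opposite signs at $\nu=1$ and $\nu=\sqrt\varkappa$. Whenever $\Omega(T_\nu)=0$, we have $Y(t)/Y(T_\nu)<1$ for all $t<T_\nu$.*

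*Proof.* Take any sequence $\Lambda\to\infty$ along which $\nu$ converges. We pass to subsequences freely. Put $w=|B|Y$. By (16) and the argument for (P2), a positive multiple of $w$ converges to $|b|y$ on $t<t_0$.

*Passage through $t_0$.* By (6) and the formula for the change in $H$, the potential for $w$ is
$$\mathcal V=|\partial_t\hat B|^2-\hat B\cdot H^1\hat B+\frac{\mathfrak h}{\Lambda|b|^2|B|^2}.$$
Here $\mathfrak h\ge c>0$ for $|t-t_0|\le1$, so $\mathcal V\ge-C$ there. By (R), for a small absolute $d$ we have $w>0$ and $\dot w\ge-Cw$ on $[t_0-d,t_0+2d]$.

Normalize $w(t_0+2d)=1$. Then $w$ is bounded and $\ddot w\ge-C$ on this interval. Its limit is therefore continuous at $t_0$, and the jump of the derivative there is nonnegative. By (16), on $t<t_\nu$,
$$w\to|b|\Upsilon,\qquad\Upsilon=\alpha_0y+\alpha_1y^\sharp\mathbf 1_{t>t_0},$$
where $\alpha_0,\alpha_1\ge0$ are not both zero.

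If $\nu=\sqrt\varkappa$, the equation stays regular at $t_0$, so $\alpha_1=0$. If $\nu=1$, then $|B|\lesssim1/\Lambda$ for $|t-t_0|\le\Lambda^{-1/2}$. The integral of $\mathcal V$ over that interval is $\gtrsim\Lambda^{1/2}$. Since $\dot w$ is bounded near $t_0$, this forces $\alpha_0=0$.

*Passage to $T_\nu$.* On $[t_0+d,T_\nu]$ we have $|B|\asymp T_\nu-t+1/\Lambda$, with constants depending on $\sigma$. Integrating $\dot Y=\Omega/|B|^2$ gives
$$|\dot\Omega(t)|\lesssim|B||Y|\lesssim1+\sup_{[t_0+d,t]}|\Omega|.$$
So $\Omega$ is uniformly Lipschitz. Its limit is $|b|^2((\nu-y)\dot\Upsilon+\dot y\Upsilon)$, and hence
$$\Omega(T_\nu)\to(|b|^2\dot y\Upsilon)(t_\nu).$$
By (17), this is positive for $\nu=\sqrt\varkappa$ and negative for $\nu=1$.

*The second claim.* Suppose $\Omega(T_\nu)=0$ along the sequence. Then $\Upsilon(t_\nu)=0$, so $\alpha_0/\alpha_1\asymp\sqrt\sigma$.

Since $B_2(T_\nu)=0$, we have $|\Omega(t)|\lesssim(T_\nu-t)^2\sup_{[t,T_\nu]}|Y|$. So $Y$ is uniformly Lipschitz near $T_\nu$, and
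$$Y(T_\nu)\to-\dot\Upsilon(t_\nu)/\dot y(t_\nu)\le-c\,\alpha_0/\sigma.$$
For $t\le t_0-d$, $Y$ converges uniformly to $\alpha_0y/(\nu-y)>-\alpha_0$. For $|t-t_0|\le d$, it is positive. On $[t_0+d,T_\nu]$ it has exactly one zero, near $t_0+4\pi$. After that zero, $\dot\Omega=\gamma_\nu B_2Y>0$. Hence $\Omega<0$ there, and $Y$ decreases strictly until $T_\nu$. Thus $Y(t)>Y(T_\nu)$ for all $t<T_\nu$, and $Y(T_\nu)<0$. ∎

Fix such a $\Lambda$ and return to $\varepsilon>0$. By (P3), insert into $U^1$ the pumped wave that converges to $-\Lambda y$, with $f=\sin$. By (P1), the resulting flow $U^2$ is admissible with each $m_\nu$.

Put $\tau_3=\varepsilon^{1/50}$. Let $T_3(\nu)$ be the simple zero of $(F^2(t,0)m_\nu)_2$ near $T+T_\nu$. By (P2), Lemma 7 and the intermediate value theorem, for some $\nu$ the pumped wave with direction $m_\nu$ has zero derivative at $T_3-\tau_3$.

Multiply the direction and the wave by suitable constants. We obtain a wave $y_3$ for which $U^2|_{[0,T_3]}$ is $(\tau_3,K_3)$-primed, with $K_3$ independent of $\varepsilon$. Along a subsequence $\nu$ converges, and
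$$\text{the limit of }y_3\text{ is strictly less than 1 before its final time.}\tag{18}$$

## 7. The cascade

### 7.1. One step

Take a $(\tau,K)$-primed flow and wave, with $\tau$ small. For a parameter $\kappa\asymp1$, set
$$\phi=\tau\dot b_2(T_*),\qquad\Lambda=\frac{\kappa}{\gamma\phi^2\tau^2},\qquad m'=F(T_*,0)^{-1}(1,1)+\Lambda m.$$
Choose a profile with $-\tau^5\le f'\le1$ and Gevrey size $\tau^{-C}$. For $f'$ one can take a normalized narrow bump minus its mean.

Suppose that Proposition 3, with $P\ge\tau^{-100}$, inserts $-\Lambda y$ and produces flows $U'$ depending continuously on $\kappa$. Since $\tau^5\Lambda|\mathfrak h|\ll1$, (7) gives
$$H'\le H+1\quad\text{at all labels, at every time when }\mathfrak h\ge0.\tag{19}$$

**Lemma 8.** *There are absolute constants $\kappa_-<\kappa_+$ and $C_1$ with the following property. For $\kappa\in[\kappa_-,\kappa_+]$, let $Y$ be a wave of $U'$ with direction $m'$, continuous in $\kappa$. Suppose that $w=|b'|Y$ satisfies*
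$$w>0,\ \ \dot w\ge-w/\tau\ \text{ on }[t_*-\tau,T_*],\qquad|w|+|\dot w|\le e^{\tau^{-1/4}}w(t_*)\ \text{ on }[0,t_*].\tag{20}$$
*Let $0<\tau'\le\tau^{100C_1}$. Then there are $\kappa$ and $T'\in(t_*+c\tau,T_*)$ such that $U'|_{[0,T']}$ is $(\tau',\tau^{-C_1})$-primed, with a multiple of $m'$ and a multiple $y'$ of $Y$. Moreover,*
$$\|y'\|_{C^2[0,t_*]}\le e^{-\tau^{-2/5}},\qquad\mathfrak h'>0\ \text{ on }[t_*,T'],\qquad|\nabla\varrho'(t_*,0)|\ge\tau^{-3}.\tag{21}$$

*Proof.* Put $t=t_*+\tau s$ with $|s|\le1$, and $\lambda(s)=s^2/2-s^3/6$. In this proof, $o(1)$ refers to $\tau\to0$.

We have $b_1=1+o(1)$ and $b_2=-\phi(1-s+o(1))$ in $C^1_s$. By (5), the function $\zeta=\Lambda(1-y)$ satisfies
$$(|b|^2\zeta_s)_s=\frac\kappa\phi(1-s+o(1)),\qquad\zeta(0)=\zeta_s(0)=0.$$
So $\zeta=\kappa\phi^{-1}(\lambda+o(1)s^2)$. Since $m^\perp\cdot m'=1$, (7) gives $b'=(1,1)+\zeta b+o(1)$ in $C^1_s$. Therefore
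$$b_1'\asymp|b'|\asymp1+s^2/\phi,\qquad|\partial_sb'|\lesssim1+|s|/\phi,\qquad b_2'=1-\kappa(1-s)\lambda+o(1)\ \text{ in }C^1_s.$$
Also $\kappa':=\phi^2\tau^2\gamma'=\kappa+o(1)$. Since $\gamma'=\nabla\varrho'(t_*,0)\cdot b'(t_*)$, this proves the last claim in (21).

The function $q=\phi^2|b'|^2Y_s/Y$ solves
$$q_s=\kappa'b_2'-\frac{q^2}{\phi^2|b'|^2}.\tag{22}$$

*Growth.* By (20), $q(-\sqrt\phi)\ge-C\phi^{3/2}$. For $|s|\le\sqrt\phi$ we have $|b'|\asymp b_2'\asymp1$. So (22) brings $q$ into the range $q\asymp\phi$ within a time $O(\phi)$, and keeps it there until $s=\sqrt\phi$. Thus on $[0,\sqrt\phi]$, $Y$ grows by a factor at least
$$\exp(c\phi^{-1/2})\ge\exp(c\tau^{-0.49}).$$
Comparison in (22) also gives $q\le C(\phi+s^2)$ on $[0,1]$.

*Tuning.* The function $(1-s)\lambda=s^2(3-s)(1-s)/6$ is strictly log-concave on $(0,1)$. Let $1/\kappa_0$ be its maximum. For $\kappa$ in a compact subset of $(\kappa_0,\infty)$, $b_2'$ has exactly two zeros $s_1<s_2$ in $[0,1]$. They depend continuously on $\kappa$, and $\partial_sb_2'(s_2)\ge c$. By (22), $q$ is positive on $[0,s_1]$ and strictly decreasing on $[s_1,s_2]$.

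For $\kappa\le2\kappa_0$, we have $b_2'\ge1/2$ on a fixed interval $[0,c]$. By (22), $q(s_1)$ is then bounded below by an absolute positive constant. On $[s_1,s_2]$ we have $q_s\ge-C$ as long as $q\ge0$. So $q(s_2)>0$ for a fixed $\kappa_-$ close to $\kappa_0$, because $s_2-s_1$ is then small.

For a large fixed $\kappa=\kappa_+$, on the other hand,
$$q(s_2-\tau'/\tau)\le o(1)+\kappa'\int_0^{s_2}b_2'\,ds<0.$$
Choose $\kappa$ such that $q(s_2-\tau'/\tau)=0$. Put $T'=t_*+\tau s_2$. Divide $m'$ by $|b'(T')|\asymp1/\phi$, and divide $Y$ by $Y(T'-\tau')$.

The equalities in the definition of "primed" now hold. On $[t_*,T']$ we have $0<y'\le1$. On $[0,t_*]$, the growth estimate and (20) give the first claim in (21). The remaining bounds in the definition hold with $K'=\tau^{-C_1}$, by (7) and the formulas above.

*The sign of $\mathfrak h'$.* On $[0,s_2]$ we have $|q|\lesssim\phi|b'|$. Before the normalization, therefore,
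$$\tau^2|b'||\dot b'||\dot Y/Y|\lesssim\phi^{-1}(1+s/\phi)\lesssim\phi^{-3/2}|b'|^{1/2},\qquad\tau^2\gamma'b_1'\asymp\phi^{-2}|b'|.$$
The second quantity dominates the first, so $\mathfrak h'>0$. ∎

### 7.2. Starting the induction

Fix $Q_0\ge\max(100C_1,5000)$. Put $\tau_{n+1}=\tau_n^{Q_0}$ and $K_{n+1}=\tau_n^{-C_1}$, so that $\tau_4\le\varepsilon^{100}$. We write $T_n$ for the final time at stage $n$, and $t_n=T_n-\tau_n$.

By (P3), insert $-\Lambda_3y_3$ into $U^2$, where $\Lambda_3\asymp\varepsilon^{-4/50}$ is as in §7.1. By (P1), the flows $U^3$ are admissible with the direction $m'$. Let $Y$ be the pumped wave. We check (20).

The coefficients $(b',\gamma')/\Lambda_3$ have the same limit as $((1-y_3)b,\gamma)$. Fix a small $d>0$. By (18), (16) and (P2), after normalization $w$ has the same limit as $|b|y_3$ for $t\le T_3-d$. In particular, for small $\varepsilon$, $\dot w/w$ at $T_3-d$ is bounded by a constant independent of $d$.

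By (15) and (19), $\mathcal V\ge-C$ on $[T_3-d,T_3]$. For small $d$, (R) and (P1) give (20).

Lemma 8 now selects $U^3$ and a primed wave $y_4$. This wave is pumped, so (P3) inserts $-\Lambda_4y_4$.

### 7.3. The inductive step

We have now reached the case $n=4$ of the following statement.

*The flow $U^{n-1}$ and the wave $y_n$ are $(\tau_n,K_n)$-primed, and were produced by Lemma 8 from the previous stage. Inserting $-\Lambda_ny_n$ as in §7.1 gives flows $U^n$ on $[0,T_n]$, continuous in $\kappa$, of size $\exp(\tau_n^{-1/5})$ and error $\exp(-1/\tau_n)$.*

Assume this for some $n\ge4$. Apply (19) twice, using (15) for $y_{n-1}$ and (21) for $y_n$. This gives
$$H^n\le H^{n-2}+2\le1/\tau_{n-1}\quad\text{on }[t_{n-1},T_n].\tag{23}$$
This interval has length at most $\tau_{n-1}$.

Before $t_{n-1}$, the inserted wave is negligible by (21), so $\|F^n\|_{C^2_tL^\infty}\le2K_n$ there. Hence, for every direction,
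$$\int_0^{t_{n-1}}\big(1+\|\nabla U^n\|_\infty+|\mathcal V|\big)dt\le CTK_n^4\le\tau_n^{-1/10}.\tag{24}$$

Define the next wave $Y$, with direction $m'$, by $w(t_{n-1})=1$ and $\dot w(t_{n-1})=0$. By (23) and (R), on $[t_{n-1},T_n]$ we have
$$w>0,\qquad-2\tau_{n-1}^{-1/2}\le\dot w/w\le\tau_n^{-C},\qquad w(t')\le2w(t)\ \text{ for }t'\le t.\tag{25}$$
Together with (24), this proves (20). Lemma 8 selects $U^n$, $T_{n+1}$ and $y_{n+1}$.

To insert $-\Lambda_{n+1}y_{n+1}$, take
$$P=\exp(\tau_n^{-1/4}),\qquad k=\exp(\tau_n^{-1/3}).$$
Let $g=w/\max w$ on $[t_{n-1},T_{n+1}]$, and extend $g$ to earlier times as a constant. By (21), $g(0)\le\exp(-\frac12\tau_n^{-2/5})$.

A second solution of (6) is $w(t)w(t')\int_{t'}^tw^{-2}$. By (25), it and its derivative are at most $\tau_n^{-C}w(t)/w(t')$. With (24), this proves (O). Lemma 4, applied with size $\exp(\tau_n^{-1/5})$ and $t_0=t_{n-1}$, gives (M2) by (23) and (24).

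Proposition 3 therefore applies. The new flows have size $k^{C_0}\le\exp(\tau_{n+1}^{-1/5})$ and error at most $\exp(-1/\tau_{n+1})$. Also $P\ge\tau_{n+1}^{-100}$. By (8),
$$\|U^{n+1}(0)-U^n(0)\|_{(j)}\le C_je^{C_0(j+1)\tau_n^{-1/4}}\Big(e^{j\tau_n^{-1/3}-\frac12\tau_n^{-2/5}}+e^{-\tau_n^{-1/3}}\Big).\tag{26}$$
These bounds are summable in $n$ for every $j$. For $j=N$ and small $\varepsilon$, their sum is at most $\varepsilon^2$. In particular, the weighted hypothesis of Lemma 4 persists, and the induction closes.

### 7.4. Proof of Theorem 1(ii)

By (26), the data $U^n(0)$ converge in Schwartz space to a datum $U_0$ with
$$\|U_0-\varepsilon(u_0,0)\|_{(N)}\le5\varepsilon^2.$$
Suppose that $T^*(U_0)>T$, and let $U$ be the solution of (1). It is bounded in $H^4$ on $[0,T]$. On $[0,T_n]$, the quantity $D_n=\|U^n-U\|_{H^3}$ satisfies
$$\dot D_n\le C(\|U\|_{H^4}+D_n)D_n+\|\mathcal F^n\|_{H^3}.$$
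Here $D_n(0)\to0$, and $\|\mathcal F^n\|_{H^3}\le\exp(C\tau_n^{-1/5}-\tau_n^{-1})\to0$. So $\sup_tD_n\to0$, and $\|\nabla\rho^n\|_\infty$ is bounded uniformly in $n$.

This contradicts the bound $|\nabla\varrho^n(t_n,0)|\ge\tau_n^{-3}$ from (21). Hence
$$T^*(U_0)\le T=C_*\varepsilon^{-2}\log^2(1/\varepsilon)+O(1).$$
Replacing $\varepsilon$ by $\varepsilon/(1+\|u_0\|_{(N)})$ completes the proof. ∎

**Scope.** The theorem concerns the worst datum of a given size. It does not assert that blowup is generic or stable, and part (ii) does not address the dispersive SQG equation also studied in [JW].

## References

[AB] L. Alpöge, T. Buckmaster, *Blowup for the Boussinesq equations with smooth forcing*, preprint, 2026.

[ABC] L. Alpöge, T. Buckmaster, M. P. Coiculescu, *Finite-time singularity formation for the three-dimensional Euler equations*, arXiv:2611.26772.

[BFM] R. Bianchini, L. Franzoi, A. Maspero, *Nonlinear instability of internal waves in the two-dimensional Boussinesq equations*, arXiv:2612.05988.

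[BM] R. Bianchini, L. Martínez-Zoroa, *Non existence of the stable 2D Boussinesq equations in H² via density-vorticity feedback*, arXiv:2609.38584.

[BMP] R. Bianchini, A. Maspero, S. Pasquali, *Instabilities of internal gravity waves in the two-dimensional Boussinesq system*, arXiv:2507.10390.

[CHX] Chen, Hou, Xiang, *On finite-time blow-up of the 2D inviscid Boussinesq equations*, preprint, 2026; cited as described in [SWZ].

[CLM] D. Córdoba, A. Laín-Sanclemente, L. Martínez-Zoroa, *Finite-time singularity via multi-layer degenerate pendula for the 2D Boussinesq equation with uniform $C^{1,\sqrt{4/3}-1-\epsilon}\cap L^2$ force*, 2025.

[CRW] R. Coifman, R. Rochberg, G. Weiss, *Factorization theorems for Hardy spaces in several variables*, Ann. of Math. 103 (1976).

[EW] T. Elgindi, K. Widmayer, *Sharp decay estimates for an anisotropic linear semigroup and applications to the surface quasi-geostrophic and inviscid Boussinesq systems*, SIAM J. Math. Anal. 47 (2015).

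[G] E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).

[GPW] Y. Guo, B. Pausader, K. Widmayer, *Global axisymmetric Euler flows with rotation*, Invent. Math. 231 (2023).

[JK] C. Jurja, H. Ko, *The effect of linear stratification on the stability of a rest state in the 2D inviscid Boussinesq system*, arXiv:2508.04514.

[JW] C. Jurja, K. Widmayer, *Long-time stability of a stably stratified rest state in the inviscid 2D Boussinesq equation*, arXiv:2408.15154.

[O] OpenAI, preprint on finite-time blowup for the unforced Euler equation, 2026; see the exposition by F. Zheng, arXiv:2610.02509.

[PW] F. Pusateri, K. Widmayer, *On the global stability of a beta-plane equation*, Anal. PDE 11 (2018).

[RT] X. Ren, G. Tian, *Global solutions to the Euler–Coriolis system*, arXiv:2405.18390.

[SW] E. M. Stein, G. Weiss, *Fractional integrals on n-dimensional Euclidean space*, J. Math. Mech. 7 (1958).

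[SWZ] F. Shao, D. Wei, Z. Zhang, *Finite-time blow-up for axisymmetric Euler equations with swirl*, arXiv:2612.10322.
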